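\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\jw}{\langle w\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\title[Strong solutions with singular attractive kernels]{Strong solutions and a sharp threshold for planar particle systems with singular attractive kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine when a planar particle system with logarithmic attraction is a function of its driving noise. For the Patlak--Keller--Segel system, whose particles collide however weak the attraction is, we prove strong existence and pathwise uniqueness for large $N$. The result is global in time in the whole subcritical regime, and holds until a macroscopic collision otherwise. It persists if the force is rotated by an angle smaller than $\pi/4$. For angles between $\pi/4$ and $\pi/2$ there is a unique weak solution but no strong solution. The same mechanism gives a drift $b\in L^2(\R^2)$ for which $dX=b(X)\,dt+dW$ has no strong solution. Krylov's theorem on drifts in $L^d(\R^d)$, $d\geq3$, is therefore false in dimension two.
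\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
This paper concerns the trajectories of the many-particle system
\begin{equation}\label{sys}
dX_i=\frac1N\sum_{j\neq i}K(X_i-X_j)\,dt+\sqrt{2\sigma}\,dB_i,\qquad i=1,\dots,N,
\end{equation}
on the torus $\Pi^2$ or on the plane, where $\sigma>0$ and the $B_i$ are independent Brownian motions. The kernel is odd and smooth away from the origin, $K(0)=0$, and near the origin
\begin{equation}\label{kernel}
K(x)=-\frac{\lambda\,x+\omega\,x^\perp}{|x|^2}+K_e(x),\qquad \lambda>0,\quad\omega\in\R,
\end{equation}
with $K_e$ smooth. On the plane we take \eqref{kernel} everywhere, with $K_e=0$.

The main example is $\omega=0$, which is the particle system behind the Patlak--Keller--Segel model. Its critical strength is $\lambda=4\sigma$. Bresch, Jabin and Wang \cite{BJW} derived the mean field limit for all $\lambda<4\sigma$. They work with entropy solutions of the Liouville equation, and one of their concluding questions is whether \eqref{sys} has strong solutions. The case $\omega\neq0$ corresponds to chemotaxis with a rotational flux \cite{EW}.

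The difficulty comes from collisions. The distance between two close particles behaves like a Bessel process of dimension $2-\lambda/(\sigma N)<2$. Particles therefore meet and separate again, infinitely often, for every $\lambda>0$ and every $N$. At each collision the gradient of the drift fails to be integrable in time, and it is not clear that the noise determines the direction in which the pair separates. We show that it does.

\begin{theorem}\label{PKS}
There is an absolute constant $C_*$ such that the following holds for $\omega=0$ and $N\geq C_*\lambda/\sigma$. From every configuration in which no three particles coincide, \eqref{sys} has a pathwise unique strong solution up to the time $\tau$ of the first triple collision. If $\lambda\leq4\sigma\frac{N-2}{N-1}$, then $\tau=\infty$ almost surely. In all cases, $\tau$ can be finite only through the collapse of more than $4\sigma N/\lambda-2$ particles.
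\end{theorem}

This covers every $\lambda<4\sigma$ for $N$ large, which is the planar regime of \cite{BJW}. No argument based on the size of the kernel can prove it. Indeed our more complete Theorem~\ref{Main} shows that, for large $N$, strong solutions exist if $|\omega|<\lambda$ and \emph{do not exist} if $|\omega|>\lambda$, although uniqueness in law holds in both cases.

The negative part has a consequence for the general theory of the equation
\begin{equation}\label{sde}
dX=b(X)\,dt+dW\qquad\text{in }\R^d.
\end{equation}
It is strongly well posed for bounded $b$ \cite{Zv,Ve}, and for $b\in L^p$ with $p>d\geq2$ \cite{KR}. The critical case $b\in L^d$ was settled for $d\geq3$ by Krylov \cite{Kr1}; see also \cite{BFGM,RZ}. To our knowledge the case $d=2$ had remained open. The answer there is negative.

\begin{theorem}\label{L2}
There is a compactly supported vector field $b\in L^2(\R^2)$, of arbitrarily small norm, smooth away from the origin and satisfying
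\[
|b(x)|\leq\frac{C}{|x|\,\log(1/|x|)}\qquad\text{near the origin},
\]
with the following property. From every starting point, \eqref{sde} has a weak solution, which is unique in law, and has no strong solution.
\end{theorem}

Adding free Brownian coordinates gives such an example in every dimension $d\geq2$, with $\sup_{x,\varrho}\varrho^{2-d}\int_{B(x,\varrho)}|b|^2$ arbitrarily small. Strong solvability is known for small drifts in the critical Morrey classes of exponent larger than $2$, see \cite{Kr2,KM}. It thus fails for the exponent $2$.

\smallskip

For $\omega=0$, weak solutions of \eqref{sys} were constructed by Fournier and Jourdain \cite{FJ} and by Cattiaux and P\'ed\`eches \cite{CP}. Their collisions were described by Fournier and Tardy \cite{FT}, and Tardy \cite{Ta} studies the process up to blow-up. As far as we know, the uniqueness statements in these works concern the law of the solution. The condition for $\tau=\infty$ in Theorem~\ref{PKS} is that of \cite{FJ}; what is new is the strong existence and the pathwise uniqueness. Van Meurs and Tardy \cite{MT} obtain strong solutions for signed Coulomb particles, under a rule which removes colliding particles. Earlier equations without strong solutions involve a path-dependent drift \cite{Ts}, a rough diffusion coefficient \cite{Ba}, or a drift of negative regularity \cite{HR}.

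Our proof compares two solutions driven by the same noise. It borrows the change of variables of Zvonkin \cite{Zv}, and the use of a power of the distance with an angular corrector from the theory of Lyapunov exponents \cite{Kh,BS}. The alternative between coalescence and splitting resembles the one in the Kraichnan model \cite{LR}. The new point is that, in the plane, the drift of the logarithmic distance in Zvonkin's coordinates has an explicit form. Its mean is of second order in the singularity and has the sign of $\omega^2-\lambda^2$.

\medskip

Section~\ref{sec2} states the main theorem, introduces the Lyapunov function in Proposition~\ref{key}, and deduces all the results from it. Section~\ref{sec3} constructs that function. The appendix contains the facts that we need on weak solutions and on multiple collisions.

\section{A two-point Lyapunov function and main result}\label{sec2}

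\subsection{The main theorem}
Let $\cX_N$ be the open set of configurations in which no three particles coincide.

\begin{definition}
A solution of \eqref{sys} is a continuous adapted $\cX_N$-valued process $X$ on $[0,\tau)$, on a filtered space carrying the Brownian motions $B_i$, such that $\int_0^t|K(X_i-X_j)|\,ds<\infty$ and \eqref{sys} holds for $t<\tau$. Here $\tau$ is the limit of the exit times from an exhaustion of $\cX_N$ by compact sets. The solution is strong if it is adapted to the completed filtration of the $B_i$.
\end{definition}

\begin{theorem}\label{Main}
Assume $|\omega|\neq\lambda$. There is $C_*$, depending only on $\omega/\lambda$, such that the following holds for $N\geq\max(2,C_*\lambda/\sigma)$ and every initial configuration in $\cX_N$.
\begin{itemize}
\item[(i)] A solution exists and is unique in law. If $\lambda\leq4\sigma\frac{N-2}{N-1}$, then $\tau=\infty$ a.s. In general, a.s.\ on $\{\tau<\infty\}$, the diameter of some group of more than $4\sigma N/\lambda-2$ particles has lower limit $0$ as $t\uparrow\tau$.
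\item[(ii)] If $|\omega|<\lambda$, the solution is strong and pathwise unique.
\item[(iii)] If $|\omega|>\lambda$, there is no strong solution, and pathwise uniqueness fails.
\end{itemize}
\end{theorem}

Theorem~\ref{PKS} is the case $\omega=0$. In case (iii), no approximation which is a function of the noise, such as a smoothed system or an Euler scheme, can converge in probability to a solution.

\subsection{The local model and the Lyapunov function}
We identify $\R^2$ with $\mathbb C$. The drift of an It\^o process means the density of its finite variation part. We consider vector fields
\begin{equation}\label{b}
b(z)=-\frac{\alpha(|z|)}{\bar z},\qquad b(0)=0,\qquad a=\re\alpha,
\end{equation}
and the local model
\begin{equation}\label{model}
\begin{split}
dD_k&=\big(b(D_k)+F_k(D,Z)\big)\,dt+dW_k,\qquad k=1,\dots,n,\\
dZ&=F_0(D,Z)\,dt+dW_0 .
\end{split}
\end{equation}
Here the $D_k$ are complex valued, $Z$ is a vector, the $W_k$ are independent standard Brownian motions, and the $F_k$ are smooth and compactly supported. We write $X=(D,Z)$. The next lemma is proved in the appendix.

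\begin{lemma}\label{weak}
Let $\alpha$ be bounded and smooth on $(0,\infty)$, with $\varrho\,\alpha'(\varrho)$ bounded. Assume that $a$ is nondecreasing near $0$ and that $0\leq a\leq\bar a<1/4$. Then \eqref{model} has a weak solution from every starting point, unique in law. The law of $(X,W)$ depends continuously on the starting point, and
\begin{equation}\label{moment}
\E\int_0^T|D_k|^{q-2}\,dt<\infty\qquad\text{for }2\bar a<q\leq1,\quad T<\infty.
\end{equation}
\end{lemma}

We parametrize $\alpha$ near $0$ by a function $\eps(\xi)$ of $\xi=\log|z|\leq\log(2R_*)$. We call $\eps$ \emph{$(m_0,\kappa)$-admissible} if it is smooth, has a constant argument $\vartheta$, and
\begin{equation}\label{adm}
\cos\vartheta>0,\quad|\cos2\vartheta|\geq m_0,\quad0<|\eps|\leq\kappa,\quad|\eps'|+|\eps''|\leq\kappa|\eps| .
\end{equation}
We then define $\alpha(e^\xi)$, $E$ and $H$ by
\begin{equation}\label{riccati}
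\alpha+a\,\eps=\eps+\frac{\eps^2+\eps'}2,\qquad E(\varrho)=\exp\int^{\log\varrho}\eps(\xi)\,d\xi,\qquad H(z)=z\,E(|z|).
\end{equation}
The complex derivatives of $H$ are
\begin{equation}\label{dH}
\partial H=\Big(1+\frac\eps2\Big)E,\qquad\bar\partial H=\frac\eps2\,\frac z{\bar z}\,E .
\end{equation}
It follows that $\frac12\Delta H=(\eps+\frac{\eps^2+\eps'}2)E/\bar z$ and $b\cdot\nabla H=-(\alpha+a\eps)E/\bar z$. Hence $H$ is harmonic for $\frac12\Delta+b\cdot\nabla$ away from $0$.

For two points $z,z'$ we set
\[
h=z-z',\quad M=\frac{z+z'}2,\quad R^2=\frac{|z|^2+|z'|^2}2,\quad r=\min(|z|,|z'|),\quad\nu=\frac Rr .
\]
Two solutions of $dD=b(D)\,dt+dW$ driven by the same noise have the generator
\[
\cL=\tfrac12\Delta_M+b(z)\cdot\nabla_z+b(z')\cdot\nabla_{z'},\qquad\text{where }\nabla_M=\nabla_z+\nabla_{z'} .
\]
The following proposition is the core of the paper.

\begin{Prop}\label{key}
For every $m_0\in(0,1]$ there are $\kappa,c_0,C_0>0$ with the following property. Let $\eps$ be $(m_0,\kappa)$-admissible, and put
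\[
\varsigma=-\operatorname{sign}(\cos2\vartheta),\qquad\Gamma=|\eps(\log R)|^2\,\frac{\nu^{3/2}}{R^2}.
\]
There is a continuous function $\Lambda$ on $\{h\neq0,\ R\leq R_*\}$, smooth where $r>0$, such that $U=e^\Lambda$ satisfies
\begin{gather}
C_0^{-1}\,|E(R)|\,|h|\leq U\leq C_0\,|E(R)|\,|h|,\label{keya}\\
c_0\Gamma\leq\varsigma\,\cL\Lambda\leq C_0\Gamma,\qquad|\nabla_M\Lambda|^2\leq C_0\Gamma,\qquad|\nabla\Lambda|\leq C_0\,\frac{\nu^{1/2}}{|h|}.\label{keyb}
\end{gather}
Moreover $|\nabla^j\Lambda|=O(r^{1/2-j})$ for $j=1,2$, locally uniformly on $\{h\neq0\}$.
\end{Prop}

We set $U=0$ when $h=0$. It\^o's formula applies to $\Lambda$, and to smooth functions of $\Lambda$, $h$ and $R$, as long as $h\neq0$. Indeed $\{r=0\}$ has codimension two, so the mollifications of $\Lambda$ obey the last bounds of the proposition uniformly. Since $r^{-3/2}$ is integrable in time by \eqref{moment}, dominated convergence applies.

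\begin{remark}
Here is the heuristic behind the sign, for a small constant $\alpha$. In the clock $dt/|D|^2$, an infinitesimal perturbation of $D$ grows at the mean rate $|\alpha|^2/2$. The factor $|E|\approx|D|^a$ decays at the rate $a^2$. The balance is $-\re(\alpha^2)/2$.
\end{remark}

We shall also use two elementary formulas. Let $S(\xi)$ be a scale function for the radial motion, that is $S'>0$ and $S''=2a(e^\xi)S'$. Put $\tilde a=\frac12(a(|z|)+a(|z'|))$ and $\beta=|h|^2/(4R^2)$. Then $\cL\log R=(\beta-\tilde a)/R^2$ and $|\nabla_M\log R|^2=(1-\beta)/R^2$. Since $|a(R)-\tilde a|\leq C|h|/R$, we obtain
\begin{equation}\label{scale}
\begin{split}
\cL R^2&=2-2\tilde a,\\
\cL S(\log R)&=\frac{S'(\log R)}{R^2}\big(\beta(1-a(R))+a(R)-\tilde a\big)\leq C\,S'(\log R)\,\frac{|h|}{R^3}.
\end{split}
\end{equation}

Finally, we record that a strong solution is stable.

\begin{lemma}\label{stable}
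In the setting of Lemma~\ref{weak}, suppose that the solution $X$ from $x$ is adapted to the filtration of $W$ up to a stopping time $\zeta>0$ of this filtration. Let $X^\delta$ be weak solutions from $x^\delta\to x$. Then $X$ can be realized on $[0,\zeta]$ on the same space as $X^\delta$, with the same noise, and $\sup_{t\leq\zeta\wedge1}|X^\delta_t-X_t|\to0$ in probability.
\end{lemma}

\begin{proof}
Write $(X_{\cdot\wedge\zeta},\zeta\wedge1)=\Phi(W)$ and apply $\Phi$ to the noise of $X^\delta$. By Lemma~\ref{weak}, $(X^\delta,W)\to(X,W)$ in law. The law of $W$ is fixed and $\Phi$ is a limit in probability of continuous maps. Hence $(X^\delta,\Phi(W))\to(X,\Phi(W))$ in law, which is the claim.
\end{proof}

\subsection{Proof of Theorem~\ref{Main}: the main steps}\

\smallskip
$\bullet$ {\em Step 1: Reduction to the local model.}
Let $x\in\cX_N$ have $n$ coinciding pairs $(i_k,j_k)$. Put $D_k=(X_{i_k}-X_{j_k})/(2\sqrt\sigma)$. Let $Z$ collect the variables $(X_{i_k}+X_{j_k})/(2\sqrt\sigma)$ and the other positions divided by $\sqrt{2\sigma}$. Near $x$, the system \eqref{sys} takes the form \eqref{model} with the constant
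\[
\alpha=\frac{\lambda+i\omega}{2\sigma N}.
\]
Lemma~\ref{weak} and the localization of martingale problems \cite[Section 4.6]{EK} give existence and uniqueness in law up to $\tau$. The rest of (i) is Lemma~\ref{triple} in the appendix.

Exchanging the two particles of a pair leaves the system invariant. Hence $F_k$ is odd in $D_k$ and even in the other $D_l$, and $F_0$ is even in every $D_l$. We cut off the $F_k$ away from $x$ in a way that preserves these parities. Then
\begin{equation}\label{parity}
|F_k|\leq C|D_k|\quad(k\geq1),\qquad|\nabla_{D_l}F_k|\leq C|D_l|\quad(k\geq0,\ l\neq k).
\end{equation}

For constant $\alpha$, the first equation of \eqref{riccati} has the constant solution
\[
\eps=a-1+\sqrt{(1-a)^2+2\alpha}=\alpha+O(|\alpha|^2).
\]
Take $m_0=\frac12|\lambda^2-\omega^2|/(\lambda^2+\omega^2)$ and $p=\min(\frac12,c_0/C_0)$. We choose $C_*$ so large that $\eps$ is $(m_0,\kappa)$-admissible, $\re\eps\leq1$, $\varsigma=\operatorname{sign}(|\omega|-\lambda)$, and
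\begin{equation}\label{p2a}
2a<p .
\end{equation}
This is possible because $p$ depends only on $m_0$. Here $E(\varrho)=\varrho^\eps$, so for $R\leq1$
\begin{equation}\label{Uh}
U\asymp R^{\re\eps}|h|,\qquad C^{-1}R\,|h|\leq U\leq C|h| .
\end{equation}
From now on constants may depend on $N$, on the kernel and on $x$.

\medskip
$\bullet$ {\em Step 2: The Lyapunov function along two solutions.}
Let $X,X'$ solve \eqref{model} with the same noise and $Z_0=Z_0'$. We write $h_k,R_k,r_k,U_k$ for the above quantities evaluated at $(D_k,D_k')$, and we put $F_k'=F_k(X')$ and $\bar U_t=\max_k\sup_{s\leq t}U_k(s)$. As long as $t\leq1$ and all $R_k\leq1$, the bounds \eqref{parity}, \eqref{Uh} and Gronwall's lemma give
\begin{equation}\label{others}
|Z-Z'|\leq C\,t\,\bar U_t,\qquad|F_k-F_k'|\leq C\Big(|h_k|+t\,\bar U_t+\sum_{l\neq k}U_l\Big).
\end{equation}
We now drop the index $k$. While $h\neq0$, the drift of $\Lambda(D,D')$ is
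\[
\mathcal D=\cL\Lambda+\nabla_M\Lambda\cdot F+\nabla_{z'}\Lambda\cdot(F'-F),
\]
and its quadratic variation has density $|\nabla_M\Lambda|^2\leq C_0\Gamma$. By \eqref{keyb}, there are $\delta_0,R_0>0$ such that
\begin{equation}\label{pert}
R\leq R_0,\quad|F-F'|\leq\delta_0\frac{|h|}{R^2}\qquad\Longrightarrow\qquad\frac{c_0}2\,\Gamma\leq\varsigma\,\mathcal D\leq2C_0\Gamma .
\end{equation}
In that case $U^{-\varsigma p}$ has a nonpositive drift, because $pC_0\leq c_0$. We shall decrease $R_0$ finitely many times.

\medskip
$\bullet$ {\em Step 3: Pathwise uniqueness for $|\omega|<\lambda$.}
Here $\varsigma=-1$. Consider two solutions of \eqref{sys} with the same noise and the same starting point. Conditioning at the first time when they differ, it is enough to show that they a.s.\ agree on some interval of positive length. If no particles coincide initially this is classical. Otherwise we use the model of Step 1, with $D_k(0)=D_k'(0)=0$.

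Fix $\eta\in(0,1)$. Let $T^\eta$ be the first time at which a solution leaves the neighborhood where the model is valid, or some $R_k$ reaches $R_0$, or $\int_0^t(1+\sum_kr_k^{p-2})\,ds$ reaches $\eta$. By \eqref{moment} and \eqref{p2a}, $T^\eta>0$ a.s. For $m>0$, let $T$ be the minimum of $T^\eta$ and of the first time when $\bar U=m$. Before $T$, \eqref{others} gives $|F-F'|\leq C_1(|h|+m)$ for each pair.

Let $\chi$ be smooth and nondecreasing, equal to $0$ on $[0,\frac12]$ and to $1$ on $[1,\infty)$. With $A=4C_1/\delta_0$, we define for each pair
\[
\Theta=U^p\,\chi\Big(\frac{|h|}{A\,m\,R^2}\Big).
\]
For $R_0$ small, the hypothesis of \eqref{pert} holds wherever $|h|\geq AmR^2/2$. In that region $\Lambda$, $\log|h|$ and $\log R$ all have drifts and quadratic variation densities of size $O(\nu^{3/2}R^{-2})$. For $\log|h|$ we use $|b(z)-b(z')|\leq C\nu|h|/R^2$.

Where $|h|>AmR^2$ we have $\Theta=U^p$, whose drift is nonpositive. Where the cutoff varies we have $U\leq CmR^2$. Since $p\leq\frac12$ and $R\leq1$,
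\begin{equation}\label{Rr}
R^{2p-2}\nu^{3/2}\leq R^{p-2}\nu^{3/2}\leq r^{p-2}.
\end{equation}
Thus the drift of $\Theta$ is at most $Cm^pr^{p-2}$ while $R>0$.

We must check that $\Theta$ gains nothing at the times when $R=0$. Apply It\^o's formula to $\Theta\,\chi(R/\delta)$, which vanishes near $\{h=0\}$. Since $\Theta\leq CR^p$, the additional terms in the drift are bounded by $Cr^{p-2}\mathbf 1_{R\leq\delta}$, again by \eqref{Rr}. Their contribution vanishes as $\delta\to0$ by dominated convergence. We conclude that
\[
\E\,\Theta(T)\leq C\,m^p\,\E\int_0^Tr^{p-2}\,ds\leq C\,m^p\,\eta .
\]

When $U=m$ we have $|h|\geq m/C\geq AmR^2$ for $R_0$ small, so that $\Theta=m^p$. Summing over the pairs gives $\Pb(\bar U_{T^\eta}\geq m)\leq C\eta$, with $C$ independent of $m$ and $\eta$. Let $m\to0$. By \eqref{others}, the two solutions agree on $[0,T^\eta]$ with probability at least $1-C\eta$. As $\eta$ is arbitrary, pathwise uniqueness follows. The Yamada--Watanabe theorem \cite[Chapter IV]{IW} then proves (ii).

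\medskip
$\bullet$ {\em Step 4: A strong solution would be stable at a collision.}
Assume now $|\omega|>\lambda$, so $\varsigma=1$, and suppose that a strong solution exists.

We first find a collision of a single pair. By \eqref{moment}, there is a time $t_0$ such that, with positive probability, $t_0<\tau$ and the particles are distinct at $t_0$. Away from collisions the drift is smooth and the noise is nondegenerate. The system can therefore come arbitrarily close to a configuration with exactly one coinciding pair, before any further collision. Near that configuration, by Girsanov's theorem, the law of $|D|$ is equivalent to that of a Bessel process of dimension $2-2a<2$. Hence, with positive probability, the first collision after $t_0$ occurs before $\tau$ and involves exactly one pair.

Conditioning on the past at that time, we obtain a strong solution of \eqref{sys} from a configuration with exactly one coinciding pair. By uniqueness in law, Lemma~\ref{stable} applies to the corresponding model, with $n=1$, $D_0=0$, and $\zeta$ the exit time from the neighborhood where the model is valid. We take for $X'=X^\delta$ the solution with $D'_0=\delta$ and $Z'_0=Z_0$. Then
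\begin{equation}\label{close}
\sup_{t\leq\zeta\wedge1}|h_t|\to0\quad\text{in probability as }\delta\to0 .
\end{equation}

\medskip
$\bullet$ {\em Step 5: The two solutions separate.}
Let $\gamma=a/2$ and $T_j=\inf\{t:U_t\geq2^{-j}\}$. Fix a large integer $j_0$, and take $\delta$ so small that $U_0<2^{-j_0}$. Let $T$ be the first time at which one of the following occurs:
\begin{itemize}
\item[(A)] $U_t\leq\bar U_t^{1+\gamma}$;
\item[(B)] $t\geq\bar U_t^{\gamma}$;
\item[(C)] $U_t=2^{-j_0}$;
\item[(D)] $t=\zeta$ or $R_t=R_0$.
\end{itemize}
By (B) and (C), $T\leq2^{-j_0\gamma}$. Before $T$ we have $U\geq U_0^{1+\gamma}>0$ and $t\bar U\leq U\leq C|h|$. So \eqref{others} gives $|F-F'|\leq C|h|$, and \eqref{pert} applies.

We claim that for $j\geq j_0$ with $2^{-j}>U_0$,
\begin{equation}\label{time}
\E\,(T\wedge T_j)\leq C\,2^{-ja}.
\end{equation}
Put $T'=T\wedge T_j$. By \eqref{pert} and \eqref{Uh}, the drift of $U^a$ is at least
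\[
c\,\frac{U^a}{R^2}\geq c\,\Big(\frac{|h|}R\Big)^aR^{a(1+\re\eps)-2}\geq c\,R^{2a}\,\frac{|h|}{R^3}.
\]
By \eqref{scale} with $S=e^{2a\xi}$, and by \eqref{parity}, the drift of $R^{2a}$ is at most $CR^{2a}|h|/R^3+CR^{2a}$. The initial value of $R^{2a}$ is at most $\delta^{2a}\leq CU_0^a$. Therefore
\[
\E R_{T'}^{2a}\leq C\,2^{-ja}+C\,R_0^{2a}\,\E T'.
\]
On the other hand the drift of $R^2$ is at least $1$ for $R_0$ small, so that
\[
\E T'\leq\E R_{T'}^2\leq R_0^{2-2a}\,\E R_{T'}^{2a}.
\]
The constants do not depend on $R_0$, and \eqref{time} follows for $R_0$ small.

Now consider the event $\bar U_T\in[2^{-j-1},2^{-j})$. If (A) occurs at $T$, then $U$ falls from at least $2^{-j-1}$, at time $T_{j+1}$, to at most $2^{-j(1+\gamma)}$. Since $U^{-p}$ stopped at $T$ is a supermartingale, this has probability at most $2^{p-j\gamma p}$. If (B) occurs at $T$, then $T\wedge T_j\geq2^{-(j+1)\gamma}$. By \eqref{time} this has probability at most $C2^{-j\gamma}$.

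Summing over $j\geq j_0$, the probability of stopping by (A) or (B) is at most $\frac14$ for $j_0$ large, uniformly in $\delta$. By \eqref{close}, the probability of stopping by (C) tends to $0$ with $\delta$. The probability of stopping by (D) has upper limit at most
\[
\Pb\big(\zeta\wedge\inf\{t:|D_t|\geq R_0/2\}\leq2^{-j_0\gamma}\big),
\]
which is at most $\frac14$ for $j_0$ large. This is a contradiction, so no strong solution exists. Pathwise uniqueness then fails by the Yamada--Watanabe theorem, and (iii) is proved.\qed

\subsection{Proof of Theorem~\ref{L2}}
We take
\[
\eps(\xi)=\frac{5\,e^{i\pi/3}}{|\xi|},\qquad\xi\leq\log(2R_*).
\]
For $R_*$ small this is $(\frac12,\kappa)$-admissible, with $\varsigma=1$. Define $\alpha$ by \eqref{riccati} on $(0,2R_*]$. It is a rational function of $1/|\xi|$, with $\alpha=\eps+O(\xi^{-2})$. In particular $a=\frac5{2|\xi|}+O(\xi^{-2})$ is positive and increasing. Extend $\alpha$ by a smooth cutoff supported in $[0,3R_*]$, and define $b$ by \eqref{b}.

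Then $b$ satisfies the stated pointwise bound, and $\|b\|_{L^2}^2\leq C/|\log R_*|$. Lemma~\ref{weak}, with $n=1$, $F_1=0$ and no variable $Z$, gives weak existence and uniqueness in law.

We have $|E(e^\xi)|\asymp|\xi|^{-5/2}$ and $S'(\xi)\asymp|\xi|^{-5}$. We may thus normalize $S(-\infty)=0$, so that $S\asymp|\xi|^{-4}$. As the scale function is finite at the origin, the solution reaches the origin with positive probability from any starting point. By conditioning at the hitting time, it suffices to exclude a strong solution $D$ from $0$.

Suppose that one exists, and let $D'$ start from $\delta$ as in Lemma~\ref{stable}. Fix $R_0\leq R_*$ so small that $\Lambda\leq-1$ when $R\leq R_0$, and let $T=1\wedge\inf\{t:R_t=R_0\}$. With $p=c_0/C_0$, the process $U^{-p}$ is a nonnegative local supermartingale until $U$ vanishes. It is therefore a.s.\ bounded, and $U>0$ on $[0,T]$.

Write $u=|\log R|$. By \eqref{keya}, $|\Lambda|\leq\log(2R/|h|)+Cu$, whence $\Lambda^2\leq Cu^2R/|h|$. The function $\Lambda\mapsto1/|\Lambda|$ is increasing and convex on $(-\infty,0)$. By \eqref{keyb} and \eqref{scale},
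\[
\cL\frac1{|\Lambda|}\geq\frac{c_0\Gamma}{\Lambda^2}\geq\frac c{u^4}\,\frac{|h|}{R^3}\geq c\,\cL S(\log R).
\]
Since $\cL R^2\geq1$ and $R^2\leq CS(\log R)$, we obtain
\[
\E T\leq\E R_T^2\leq C\,\E S(\log R_T)\leq C\,S(\log\delta)+C\,\E\frac1{|\Lambda_T|}.
\]
By Lemma~\ref{stable}, $\sup_{t\leq1}|h_t|\to0$ in probability. So the right-hand side tends to $0$ with $\delta$. But the lower limit of $\E T$ is at least $\E(1\wedge\inf\{t:|D_t|\geq R_0/2\})>0$. This contradiction proves the theorem.\qed

\section{Construction of the Lyapunov function}\label{sec3}
In this section $\kappa\leq1/8$ is small, and constants are absolute unless stated otherwise. We write $\eps_R=\eps(\log R)$, $E_R=E(R)$ and
\[
w=\frac Mh,\qquad\jw=\Big(|w|^2+\frac14\Big)^{1/2}=\frac R{|h|}.
\]
Since $z=h(w+\frac12)$ and $z'=h(w-\frac12)$, the ratio $\nu=\jw/\min_\pm|w\pm\frac12|$ is a function of $w$. If $\jw\geq2$, the segment $[z',z]$ lies in the annulus $R/2\leq|\zeta|\leq2R$, and $\nu\leq2$.

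\subsection{The distance in harmonic coordinates}
Put
\[
y=H(z)-H(z'),\qquad P=\partial H(z)-\partial H(z'),\qquad Q=\bar\partial H(z)-\bar\partial H(z').
\]

\begin{lemma}\label{harm}
We have $y=E_R\,h\,(1+O(\kappa))$ and
\[
\big|\nabla\log|y|\big|\leq\frac C{|h|},\qquad\big|\nabla_M\log|y|\big|\leq\frac{C|\eps_R|\,\nu^{1/4}}R .
\]
Moreover, for $w\neq0$,
\begin{equation}\label{Llog}
\frac{R^2}{|\eps_R|^2}\,\cL\log|y|=-\frac{\cos2\vartheta}2+\frac12\re\Big(e^{2i\vartheta}\frac{w^2}{\bar w^2}\Big)+O\Big(\kappa+\frac{\nu^{1/2}}{\jw}\Big).
\end{equation}
\end{lemma}

\begin{proof}
Let $0<|\zeta|\leq2R$. By \eqref{adm}, $|\eps(\log|\zeta|)|\leq C|\eps_R|(R/|\zeta|)^\kappa$. Hence $\int_{\log R}^{\log|\zeta|}\eps$ has modulus at most $C|\eps_R|(R/|\zeta|)^{1/4}$. Its real part is bounded above by $C$, since $\re\eps>0$. From \eqref{dH} we get $|\nabla H(\zeta)|\leq C|E_R|$ and
\begin{equation}\label{near}
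|\partial H(\zeta)-E_R|+|\bar\partial H(\zeta)|\leq C\,|\eps_R|\,|E_R|\,(R/|\zeta|)^{1/4}.
\end{equation}
One endpoint of $[z',z]$ has modulus at least $R$, so the average of $(R/|\zeta|)^{1/4}$ over this segment is bounded. Integrating \eqref{near} along the segment gives the estimate on $y$. The first gradient bound follows.

Since $H$ is harmonic, along the two-point motion $dy=P\,dW+Q\,d\bar W$. As $(dW)^2=0$ and $dW\,d\bar W=2\,dt$, this yields the exact formula
\begin{equation}\label{exact}
\cL\log|y|=-2\re\frac{PQ}{y^2},\qquad\text{and}\qquad\big|\nabla_M\log|y|\big|\leq\frac{|P|+|Q|}{|y|}.
\end{equation}

If $\jw\leq2$, then $|y|\geq c|E_R|R$, and $|P|+|Q|\leq C|\eps_R||E_R|\nu^{1/4}$ by \eqref{near}. Both remaining claims follow, since every term of \eqref{Llog} is then $O(\nu^{1/2}/\jw)$.

If $\jw\geq2$, put $v=1/w$ and parametrize the segment by $\zeta=M(1+tv)$, $|t|\leq\frac12$. Along it,
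\[
\frac{d}{dt}\log|\zeta|=\re v+O(|v|^2),\qquad\frac d{dt}\arg\zeta=\im v+O(|v|^2).
\]
Also $\eps=\eps_R(1+O(\kappa))$, $E=E_R(1+O(\kappa))$ and $\eps'=O(\kappa|\eps_R|)$ there. Differentiating \eqref{dH} in $t$ and integrating, we find
\[
\begin{split}
P&=\eps_RE_R\,\big(\re v+O(\kappa|v|+|v|^2)\big),\\
Q&=\eps_RE_R\,\frac M{\bar M}\,\big(i\im v+O(\kappa|v|+|v|^2)\big).
\end{split}
\]
Together with $y=E_RMv(1+O(\kappa))$, this gives the bound on $\nabla_M\log|y|$. Since $4i\re v\im v=v^2-\bar v^2$, it also gives
\[
4|M|^2\,\frac{PQ}{y^2}=\eps_R^2\Big(1-\frac{\bar v^2}{v^2}+O(\kappa+|v|)\Big).
\]
Finally $\bar v/v=w/\bar w$ and $|M|^2=R^2(1+O(|v|^2))$, so \eqref{Llog} follows from \eqref{exact}.
\end{proof}

\subsection{Two correctors}
The first corrector removes the oscillating term of \eqref{Llog}. Let
\[
G_1(w)=\frac{\re(e^{2i\vartheta}w^4)}{16\,(1+|w|^2)^2}.
\]
Then $\jw^j|\nabla^jG_1|\leq C$ for $j\leq2$. Since $\Delta e^{4i\arg w}=-16\,e^{4i\arg w}/|w|^2$,
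\begin{equation}\label{G1}
\jw^2\Delta G_1=-\re\Big(e^{2i\vartheta}\frac{w^2}{\bar w^2}\Big)+O\Big(\frac1{\jw}\Big).
\end{equation}

The error $\nu^{1/2}/\jw$ in \eqref{Llog} is not small when $|h|$ is comparable to $R$. The second corrector spreads it over many scales. This is possible because Brownian motion in the plane is recurrent.

\begin{lemma}\label{G2}
For every $\eta\in(0,\frac14]$ there is a bounded continuous function $G_2$, smooth away from $\pm\frac12$, such that
\[
\jw^2\Delta G_2\geq c\,\frac{\nu^{3/2}}{\jw}-C\eta,\qquad\jw^j|\nabla^jG_2|\leq C\nu^{j-1/2}\quad(j=1,2).
\]
\end{lemma}

\begin{proof}
Let $g(0)=0$ and $g'(t)=t^{-1/2}(1+t)^{-1/2-\eta}$, so that $g$ is bounded. Put $t_\pm=|w\pm\frac12|$ and $G_2=g(t_+)+g(t_-)$. We have $1+t_\pm\asymp\jw$, which gives the bounds on the derivatives.

Let $\psi(t)=(1+t)^{1/2}t^{-3/2}$. Then $\psi(t_+)+\psi(t_-)\asymp\nu^{3/2}/\jw$, and
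\[
(1+t)^2\Big(g''+\frac{g'}t\Big)=\frac12\,(1-2\eta t)\,(1+t)^{-\eta}\,\psi(t).
\]
For $t\leq1/(4\eta)$ this is at least $\psi(t)/8$. For $t\geq1/(4\eta)$ it is at least $-\sqrt2\,\eta$, while $\psi(t)\leq C\eta$. This proves the lower bound.
\end{proof}

\subsection{Proof of Proposition~\ref{key}}
For a constant $B\geq1$ to be chosen, we set
\[
\Lambda=\log|y|+|\eps_R|^2\,G(w),\qquad G=G_1+\varsigma\,B\,G_2 .
\]
Below, $C'$ denotes constants that may depend on $B$ and $\eta$.

By \eqref{adm} and \eqref{riccati}, $|b(z)|\leq C\kappa/|z|$ and $|\nabla b(z)|\leq C\kappa/|z|^2$. Distinguishing $\jw\leq2$ from $\jw\geq2$, we get
\[
|b(z)|+|b(z')|\leq\frac{C\kappa\nu}R,\qquad|b(z)-b(z')|\leq\frac{C\kappa\nu|h|}{R^2}.
\]
The difference $h$ carries no noise. Hence $w=M/h$ has martingale part $dW/h$ and a drift bounded by $C\kappa\nu\jw/R^2$. Therefore
\[
\Big|R^2\cL G-\frac12\jw^2\Delta G\Big|\leq C'\kappa\,\nu^{3/2},\quad|\nabla_MG|\leq\frac{C'\nu^{1/2}}R,\quad|\nabla G(M/h)|\leq\frac{C'\nu^{1/2}}{|h|},
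\]
where the last gradient is taken in $(z,z')$.

Next, $|\cL\log R|\leq C/R^2$ and $|\nabla\log R|\leq C/R$. By \eqref{adm}, the amplitude $|\eps_R|^2$ then satisfies
\[
R^2\big|\cL|\eps_R|^2\big|+R\,\big|\nabla|\eps_R|^2\big|\leq C\kappa\,|\eps_R|^2 .
\]
Combining these bounds with \eqref{Llog}, \eqref{G1} and Lemma~\ref{G2}, we obtain
\[
\frac{R^2}{|\eps_R|^2}\,\varsigma\,\cL\Lambda\geq\frac{m_0}2+(cB-C)\,\frac{\nu^{3/2}}{\jw}-CB\eta-C'\kappa\,\nu^{3/2}.
\]
Choose first $B$ with $cB-C\geq1$, and then $\eta$ with $CB\eta\leq m_0/4$. Since $\nu\leq2$ when $\jw\geq2$, we have
\[
\frac{m_0}4+\frac{\nu^{3/2}}{\jw}\geq\frac{m_0}{12}\,\nu^{3/2}.
\]
For $\kappa$ small in terms of $m_0$, this proves $\varsigma\cL\Lambda\geq c_0\Gamma$ with $c_0=m_0/24$.

The upper bounds in \eqref{keyb} follow from the same estimates and Lemma~\ref{harm}. The bound \eqref{keya} holds because $G$ is bounded. Finally, near $\{r=0\}$ and away from $\{h=0\}$, we have $\nabla H=O(1)$, $\nabla^2H=O(1/r)$ and $\nabla^jG=O(r^{1/2-j})$. This gives the last assertion.\qed

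\section{Appendix}

\subsection{Weak solutions of the local model}
\begin{proof}[Proof of Lemma~\ref{weak}]
Write $\varrho=|D_k|$. For $\eta>0$, the drift of $(\varrho^2+\eta^2)^{q/2}$ is at least
\[
q\,(\varrho^2+\eta^2)^{q/2-1}\Big(\frac q2-\bar a-C\varrho\Big)\geq c\,(\varrho^2+\eta^2)^{q/2-1}-C .
\]
The drift of $\varrho^2$ is at most $2+C\varrho$, so $\E\varrho_T^2$ is finite. Letting $\eta\to0$ proves \eqref{moment}, with a bound locally uniform in the starting point. In particular no time is spent at $0$.

The same bound holds, uniformly in $\eta'$, when $b$ is replaced by the Lipschitz field $-\alpha(|z|)z/(|z|^2+\eta'^2)$. With $q=\frac12$, it shows that the drifts are bounded in $L^{3/2}(dt\otimes d\Pb)$ and that little time is spent near $0$. The laws of $(X,W)$ are thus tight as $\eta'\to0$, and their limits are weak solutions. The same compactness applies to solutions with converging starting points. As $W$ is a function of $X$, continuity will follow from uniqueness in law.

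For uniqueness we may assume that all $F_k$ vanish, by Girsanov's theorem. Write $D_k=\varrho_ke^{i\theta_k}$, and define independent Brownian motions by $d\beta_k+i\,d\tilde\beta_k=e^{-i\theta_k}dW_k$. Then
\[
d(\varrho_k^2)=2(1-a(\varrho_k))\,dt+2\varrho_k\,d\beta_k .
\]
This drift is one-sided Lipschitz in $\varrho_k^2$. By the one-dimensional argument of Yamada and Watanabe, $\varrho_k$ is the unique strong solution of this equation.

Let $(\mathcal G_t)$ be the filtration enlarged by the whole paths of $W_0$ and of the $\beta_k$. The $\tilde\beta_k$ are still Brownian motions for $(\mathcal G_t)$. Where $\varrho_k>0$,
\[
d\theta_k=-\frac{\im\alpha(\varrho_k)}{\varrho_k^2}\,dt+\frac{d\tilde\beta_k}{\varrho_k}.
\]
Fix $s<t$ and $\ell\in\mathbb Z^n$, and let $I=\{k:\ell_k\neq0\}$. On the event that $\varrho_k>0$ on $[s,t]$ for all $k\in I$,
\begin{equation}\label{skew}
\E\big[e^{i\ell\cdot\theta(t)}\,\big|\,\mathcal G_s\big]=e^{i\ell\cdot\theta(s)}\exp\Big(-\sum_{k\in I}\int_s^t\Big(i\ell_k\im\alpha(\varrho_k)+\frac{\ell_k^2}2\Big)\frac{du}{\varrho_k^2}\Big).
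\end{equation}

Suppose instead that these $\varrho_k$ are positive at time $t$ but that one of them vanishes in $[s,t)$. Let $g$ be the last such time, say $\varrho_k(g)=0$. After $g$ we have $d\varrho_k\leq dt/(2\varrho_k)+d\beta_k$. Integrate this from the last time before $g+u$ at which $\varrho_k\leq\sqrt u$. L\'evy's modulus of continuity gives $\varrho_k(g+u)^2\leq Cu\log(1/u)$ for small $u$, with a random constant. Hence $\int_g^tdu/\varrho_k^2=\infty$. Applying \eqref{skew} from rational times decreasing to $g$, we see that the conditional expectation vanishes on this event.

The conditional law of $X_t$ given the past at time $s$ is therefore a fixed function of $X_s$ and $t-s$. This determines the law of $X$.
\end{proof}

\subsection{Multiple collisions}
The following Bessel argument goes back to \cite{FJ}. We include it to cover the torus and the case $\omega\neq0$.

\begin{lemma}\label{triple}
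If $N\geq3\lambda/(2\sigma)$, every solution of \eqref{sys} satisfies the assertions on $\tau$ in Theorem~\ref{Main}(i).
\end{lemma}

\begin{proof}
On the plane, $\sum_i|X_i|^2$ has a constant drift, so no particle escapes to infinity. For a group $I$ of $k\geq3$ particles, let $S_I=\frac1k\sum_{i<j\in I}|X_i-X_j|^2$. Suppose that $S_I$ is small and that the other particles stay at a fixed distance from the group. Then $S_I$ has quadratic variation density $8\sigma S_I$ and drift
\[
(k-1)\Big(4\sigma-\frac{\lambda k}N\Big)+O(S_I).
\]
Put $n_*=4\sigma N/\lambda\geq6$. The drift of $\log S_I$ is thus bounded below whenever
\begin{equation}\label{dim}
(k-1)(n_*-k)\geq n_* .
\end{equation}

Fix $T<\infty$, and let $m_k$ be the infimum of $S_I(t)$ over $|I|=k$ and $t<\tau\wedge T$, with $m_{N+1}=\infty$. We claim that, under \eqref{dim}, $m_{k+1}>0$ implies $m_k>0$ almost surely. Stop the process when some group of $k+1$ particles has $S_J\leq d_1$. Until then, a group $I$ of $k$ particles with $S_I\leq d_2$ is isolated, if $d_2\ll d_1$. Let $f$ be smooth, equal to the logarithm near $0$ and constant on $[d_2,\infty)$. Then $f(S_I)$ is bounded above and its drift is bounded below. It therefore remains a.s.\ bounded below. Letting $d_1\to0$ proves the claim.

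If $\tau<T$, then $m_3=0$. Condition \eqref{dim} holds for $3\leq k\leq n_*-2$, by concavity in $k$. So $m_k=0$ for some $k$ with $n_*-2<k\leq N$. If $\lambda\leq4\sigma\frac{N-2}{N-1}$, then \eqref{dim} holds for all $3\leq k\leq N$, and $\tau<T$ is impossible.
\end{proof}

\begin{remark}
For the logarithmic potential in dimension $d\geq3$, the same computation holds with $2d\sigma$ in place of $4\sigma$ in the drift of $S_I$, and it also applies to $k=2$. It excludes all collisions when $\lambda<2d\sigma$ and $N$ is large. Strong solutions then exist by the classical theory, so the difficulty addressed here is specific to the plane.
\end{remark}

\section*{Conclusion}
For large $N$, the Patlak--Keller--Segel particle system is determined by its noise, although its particles keep colliding. This is due to the direction of the force, since a sufficiently rotated force of the same size destroys the property. In the plane it can be destroyed even by an arbitrarily small square integrable drift.

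Several questions are not settled here.
\begin{itemize}
\item We do not treat the borderline case $|\omega|=\lambda$, where the next order in $1/N$ should decide.
\item The constant $C_*$ is not computed, and the lower bound on $N$ is really used, in \eqref{adm} and \eqref{p2a}. We do not know whether pathwise uniqueness holds for $\omega=0$ and all $N>\lambda/\sigma$.
\item Near and above the critical strength, macroscopic groups collide and separate again before the final explosion \cite{FT}. Our result stops at the first such collision.
\item The drift of Theorem~\ref{L2} has a rotational part. Do all gradient drifts in $L^2(\R^2)$ admit strong solutions?
\end{itemize}

\end{document}
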